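# Bose glass in a speckle potential: The exact T² law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-temperature equation of state of interacting bosons in the insulating phase of a three-dimensional speckle potential. The gas is described by hard-core lattice bosons, and the disorder correlation length is arbitrary. For every disorder intensity and almost every sufficiently small density, we prove that the thermal energy is $(\pi^2/6)\kappa T^2+o(T^2)$, where $\kappa=\partial n/\partial\mu$ is the ground-state compressibility. At strong disorder the law holds at almost every density. The Bose glass thus obeys Sommerfeld's relation between entropy and compressibility, with the constant of the ideal Fermi gas. The main step is to show that localized bosons enter the ground state one at a time.

## 1. Introduction

The Bose glass is the compressible insulator formed by repulsive bosons in a random potential. Fisher et al. [1] argued that its excitations have a finite density of states at zero energy, so that its energy grows as $T^2$. Linear specific heats in disordered Bose systems have since been discussed in the limit of decoupled sites and in approximate theories [2, 3]. For hard-core bosons on a chain, the question reduces to one about free fermions [4]. Rigorous work in higher dimensions has dealt with other properties, such as localization in disordered rotor arrays [5] and the presence or absence of condensation among random obstacles [6].

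Experimentally, the heat capacity has been used to look for this phase in adsorbed helium films [7]. For ultracold gases, Pilati, Giorgini, Modugno and Prokof'ev [8] simulated hard spheres in a 3D speckle field. They fitted a $T^2$ law to the energy of the degenerate normal gas and took it as evidence of a Bose glass. The coefficient was a fit parameter, and the normal phase could not be followed to $T=0$.

In this work we prove the law in the limit $T\to0$ and find its coefficient. We know of no earlier derivation for interacting bosons with nonzero hopping in more than one dimension.

We represent the short-range repulsion by a hard core on a cubic lattice:

$$
H_\Lambda=\sum_{x\in\Lambda}(6+v_x)\,n_x-\sum_{\langle xy\rangle\subset\Lambda}\big(b_x^\dagger b_y+b_y^\dagger b_x\big),\qquad n_x\in\{0,1\}. \tag{1}
$$

Here $\Lambda$ is a cube or a torus. The units are the lattice spacing $d$ and the energy $\hbar^2/2md^2$, and $k_B=1$. This is the usual lattice regularization of a dilute gas, with scattering length $a\simeq0.315\,d$. The speckle potential $v$, of mean $V_0$, is defined in section 2.

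Let $e(n,T)$ and $s(n,T)$ be the energy and entropy per site at density $n$ in the thermodynamic limit. Let $\bar n(\mu)$ be the ground-state density at chemical potential $\mu$.

**Theorem.** *For every $V_0>0$ there is $n_*>0$ with the following property. At almost every density $n\in(0,n_*)$, the compressibility $\kappa=d\bar n/d\mu$ exists and is positive and finite, and as $T\to0$*

$$
e(n,T)-e(n,0)=\frac{\pi^2}{6}\,\kappa T^2+o(T^2),\qquad s(n,T)=\frac{\pi^2}{3}\,\kappa T+o(T). \tag{2}
$$

*If $V_0$ is large enough, one can take $n_*=1$.*

At these densities there is no condensate at any temperature, as shown in (15) below. Localization and a finite compressibility would not by themselves give (2). Excitations at fixed particle number could add entropy without adding compressibility. Particles entering in pairs would give less entropy for the same compressibility. Both possibilities have to be excluded.

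Section 2 describes the random field, and section 3 the world-line method. Section 4 studies the energies needed to add a particle and gives the upper bound in (2). Localization is established in section 5. Section 6 contains the main step, which rules out simultaneous additions. The theorem is proved in section 7, and section 8 gives our conclusions.

## 2. Speckle potential

We take $v_x=V_0|\varphi_x|^2$, where $\varphi$ is a centred, stationary, circular complex Gaussian field of unit variance. Its spectral density $S(k)$ is assumed to be smooth on the Brillouin zone and to satisfy $S\ge\sigma^2>0$. A Gaussian filter of any width, sampled on the lattice, is of this type. The correlation length can therefore be of order $100a$, as in [8]. On the torus $\mathbb T_R$ of side $R$ we use the same $S$ at the allowed momenta.

Disorder averages and probabilities are written $\mathbb E$ and $\mathbb P$. Distances are in the maximum norm, and $Q_L(x)$ is the cube of radius $L$ centred at $x$. We use two properties of the field.

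**(S1)** We can write $\varphi=\bar\varphi+\sigma\xi$, where the $\xi_x$ are standard complex Gaussians, independent of each other and of $\bar\varphi$. Given $\bar\varphi$, the $v_x$ are independent, with probability densities at most $\varrho=1/(V_0\sigma^2)$. They also satisfy $\mathbb P(v_x>w\mid\bar\varphi)\ge e^{-\varrho w}$, because shifting a centred Gaussian lowers the mass of a centred disc.

**(S2)** The fields on two cubes of radius $L$, separated by at least $L$, are independent up to a total variation error smaller than any power of $1/L$. On a cube of radius at most $R/8$, the torus field and the infinite-volume field agree up to an error smaller than any power of $1/R$.

To see (S2), note that the covariance decays faster than any power and that all covariance matrices are at least $\sigma^2$. Pinsker's inequality then bounds the total variation distance by a constant times the Hilbert–Schmidt distance of the covariances.

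We write $\beta=1/T$ and

$$
\Xi(\beta,\mu)=\mathrm{Tr}\,e^{-\beta(H-\mu N)},\qquad W(\mu,T)=T\ln\Xi .
$$

Values at $T=0$ are limits as $T\to0$. Cutting a bond changes $W$ by at most one, so the standard thermodynamic limit applies. The pressure $p(\mu,T)$ is the limit of $p_R=R^{-3}\,\mathbb E W_{\mathbb T_R}$, and also the almost sure limit of $W/|\Lambda|$ in growing cubes. We have $\bar n=\partial_\mu p(\mu,0)$.

Constants $c,C$ may depend on $S$ and $V_0$, but not on the volume or the temperature.

## 3. World-line method

### 3.1. Switching

Put $\epsilon_x=6+v_x-\mu$. Expanding in the hopping expresses $\Xi$ as a sum over occupations $n_x(s)\in\{0,1\}$ that are periodic in $s\in[0,\beta]$. They change only by jumps of one particle along a bond. The weight is $\exp(-\int\sum_x\epsilon_xn_x\,ds)$, and the jump times are integrated with Lebesgue measure.

The Green function $G_\Lambda(x,s;y,s')$ is the weight, divided by $\Xi$, of configurations with a particle removed at $(x,s)$ and one inserted at $(y,s')$. Hölder's inequality for traces gives $0\le G\le1$. For a cube $Q\ni x$, define

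$$
\hat G_\Lambda(x,y)=\int_0^\beta G_\Lambda(x,0;y,s)\,ds,\qquad \Gamma_Q(x)=\sum_{(z,z')\in\partial Q}\hat G_Q(x,z).
$$

Here $\partial Q$ is the set of bonds from $z\in Q$ to $z'\notin Q$. The kernel $\hat G$ is symmetric, and on a single site it is at most $1/|\epsilon_x|$.

Take two configurations, called replicas, and mark the time segments on which they differ. Any arrival, departure, removal or insertion in one replica is the endpoint of exactly one marked segment at that site. Joining the segments across jumps therefore produces disjoint curves.

*Switching* a curve means exchanging the two replicas along it. This transfers each event on the curve to the other replica and preserves the product of the weights. If the switch stops inside a segment, it creates a removal in one replica and an insertion in the other.

The technique goes back to random currents [9]. Path switching for XY and dimer models appears in [10, 11], and inequality (3) below is of Simon–Lieb type [12, 11].

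**Lemma 1.** *For $x\in Q\subset\Lambda$,*

$$
G_\Lambda(x,s;y,s')\le G_Q(x,s;y,s')\mathbf 1_{y\in Q}+\sum_{(z,z')\in\partial Q}\int_0^\beta G_Q(x,s;z,r)\,G_\Lambda(z',r;y,s')\,dr, \tag{3}
$$

$$
\big|\langle n_x\rangle_\Lambda-\langle n_x\rangle_Q\big|\le\Gamma_Q(x). \tag{4}
$$

*For two independent replicas on $\Lambda$, with joint law $\Pr$,*

$$
\Pr\big[(y,s)\text{ and }(y',s')\text{ lie on one curve}\big]\le2\,G_\Lambda(y,s;y',s')\,G_\Lambda(y',s';y,s). \tag{5}
$$

*Proof.* For (3), put replica 1 on $\Lambda$, with the removal and the insertion, and put replica 2 on $Q$. Mark segments only inside $Q$. The curve starting at $(x,s)$ ends either at $(y,s')$ or at a jump of replica 1 across $\partial Q$. Switch it.

In the first case, the removal and the insertion both pass to replica 2. In the second case, the inner half of the jump passes to replica 2, where particle conservation makes it an insertion at $(z,r)$. The outer half stays in replica 1 as a removal at $(z',r)$. The map preserves weights and is undone by switching again, which gives (3).

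For (4), use the same pair of systems without removals or insertions. Closed curves through $(x,0)$ contribute zero to the mean of $n^{(1)}_x-n^{(2)}_x$, by switching. If the curve is open, switch the part that leaves $(x,0)$ forward in time, up to its end on $\partial Q$. For each sign of $n^{(1)}_x-n^{(2)}_x$, the probability is then bounded by the sum over $\partial Q$ of $\int G_QG_\Lambda\,dr$. This is at most $\Gamma_Q(x)$, since $G_\Lambda\le1$.

For (5), switch the arc that leaves $(y,s)$ forward in time and ends at $(y',s')$. The factor 2 counts which replica is occupied at $(y,s)$. ∎

### 3.2. Loops

Let both replicas live on $\Lambda$, without removals or insertions. Record only the sum $m=n^{(1)}+n^{(2)}\in\{0,1,2\}$ and its jumps. The curves are the lines on which $m=1$, and they form closed loops.

To recover the replicas, we label each segment by the replica that occupies it. The label changes exactly when a curve reverses its direction in time. Each loop thus has two labellings, and the weight of $m$ is

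$$
2^{\#\text{loops}}\exp\Big(-\int\sum_x\epsilon_xm_x\,ds\Big). \tag{6}
$$

A loop that winds $w$ times around the time circle contributes $\pm w$ to $N_1-N_2$.

Within a time window, call a curve *crossing* if it joins the bottom of the window to the top. Each crossing curve contributes $\pm1$ to $N_1-N_2$, and the other curves contribute zero.

## 4. Addition energies

Let $E_N$ be the ground-state energy with $N$ particles. We call the differences $\mu_k=E_k-E_{k-1}$ the *levels* of $\Lambda$.

The levels are nondecreasing in $k$. To see this, let $Y_N$ be the sum of all matrix elements of $e^{-\beta H}$ in the $N$-particle occupation basis. It counts configurations on $[0,\beta]$ with free ends. Given $m$, with $2N$ particles in total, $N_1-N_2$ is a sum of an even number of independent signs. The value 0 is at least as likely as 2, so $Y_N^2\ge Y_{N+1}Y_{N-1}$. By Perron–Frobenius, $-\beta^{-1}\ln Y_N\to E_N$, and therefore $\mu_{N+1}\ge\mu_N$.

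In particular, $W(\mu,0)=\sum_k(\mu-\mu_k)_+$.

### 4.1. Finite temperature

**Lemma 2.** *For every potential and every $T>0$,*

$$
0\le\Phi:=\frac{W(\mu,T)-W(\mu,0)}{T}\le\sum_k\ln\big(1+e^{-|\mu_k-\mu|/T}\big). \tag{7}
$$

*Proof.* The lower bound is clear. For the upper bound, we first show that

$$
|\Xi(\beta,\mu+i\pi T/2)|^2\le\Xi(2\beta,\mu). \tag{8}
$$

For free fermions this is an equality, an instance of the relation between Rényi entropy and counting statistics [13].

The left side of (8) counts pairs of replicas with the factor $i^{N_1-N_2}$. Each loop then has weight $i^w+i^{-w}$ in place of 2. The right side counts pairs that are exchanged at time $\beta$. A loop then has two consistent labellings if $w$ is even and none if $w$ is odd. Since $|i^w+i^{-w}|$ is 2 for even $w$ and 0 for odd $w$, (8) follows.

The function $\ln|\Xi(\beta,\zeta)|$ is subharmonic in $\zeta$ and is bounded above by a function of linear growth. Poisson's formula for the strip $|\mathrm{Im}\,\zeta|\le\pi T/2$, together with (8), gives

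$$
W(\mu,T)\le\int\frac{W(\mu+u,T/2)}{\pi T\cosh(u/T)}\,du .
$$

We iterate this inequality. The Fourier transforms of the kernels multiply to

$$
\prod_{j\ge1}\frac1{\cosh(\pi Tq/2^j)}=\frac{\pi Tq}{\sinh\pi Tq},
$$

which is the transform of $[4T\cosh^2(u/2T)]^{-1}$. The function $W$ is uniformly Lipschitz in $\mu$ and converges uniformly as $T\to0$, so we may pass to the limit. The final kernel maps $(\mu-\mu_k)_+$ to $T\ln(1+e^{(\mu-\mu_k)/T})$, which proves (7). ∎

If $\mu$ is at distance $\Delta$ from the levels of a cube $Q$, it follows that for all $T$

$$
\hat G_Q(x,y)\le3|Q|/\Delta. \tag{9}
$$

Indeed, split both propagators in $G$ into the ground state of $H-\mu N$ and its complement. The term with two ground states vanishes. Each term with one ground state contributes at most $1/\Delta$, because changing $N$ costs at least $\Delta$. By Hölder's inequality and (7), the remaining term is at most $\beta(1-e^{-\Phi})\le\beta|Q|e^{-\beta\Delta}\le|Q|/\Delta$.

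### 4.2. Average over one site

Each $E_N$ is a simple eigenvalue and hence analytic in $v$. Define the profile of a level by

$$
u_k(x)=\frac{\partial\mu_k}{\partial v_x}=\langle n_x\rangle_k-\langle n_x\rangle_{k-1},\qquad\sum_xu_k(x)=1,
$$

where $\langle\cdot\rangle_N$ is the $N$-particle ground state. The profile need not be positive. Coinciding levels have equal profiles, because $\mu_{k+1}-\mu_k\ge0$ has zero gradient wherever it vanishes.

The next estimate follows the averaging ideas of Wegner [14] and of Aizenman and Wehr [15].

**Lemma 3.** *Let $F(\mu')\ge0$ depend on the disorder only through $\bar\varphi$ and $(v_y)_{y\ne x}$. Then*

$$
\mathbb E\sum_ku_k(x)^2F(\mu_k)\le\varrho\int\mathbb EF(\mu')\,d\mu'. \tag{10}
$$

*Proof.* Fix all variables except $v_x$. A change of variables gives

$$
\int dv_x\sum_ku_k(x)^2F(\mu_k)=\int d\mu'\,F(\mu')\sum_k\ \sum_{v_x:\,\mu_k=\mu'}|u_k(x)| .
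$$

For almost every $\mu'$, the double sum is the total size of the jumps of $\langle n_x\rangle$ as a function of $v_x$, at $T=0$ and chemical potential $\mu'$. This function is monotone with values in $[0,1]$, so the sum is at most one. Now use (S1). ∎

Let $M_\Lambda(J)$ be the number of levels in an interval $J$. Since $1\le|\Lambda|\sum_xu_k(x)^2$, Lemma 3 gives

$$
\mathbb EM_\Lambda(J)\le\varrho\,|\Lambda|^2|J|. \tag{11}
$$

## 5. Localization

Inequalities (3), (9) and (11) allow us to run the multiscale analysis of Fröhlich and Spencer [16] on the interacting Green function. Fix $K=300$ and $\theta=2K+32$.

**Lemma 4.** *There are $L_0$ and $\mu_*>0$ such that, for all $\mu\le\mu_*$, $T>0$ and $L=50^jL_0$ with $j\ge0$,*

$$
P_L:=\mathbb P\big[\Gamma_{Q_L(x)}(x)>L^{-\theta}\big]\le L^{-K}. \tag{12}
$$

*If $V_0$ is large enough, $\mu_*$ is arbitrary.*

*Proof. Induction step.* Assume (12) at scale $L$. Call $x$ bad if the event in (12) occurs, and let $\Lambda=Q_{50L}(0)$. We discard two events.

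- Two bad sites of $\Lambda$ are more than $4L$ apart. By (S2), this has probability at most $CL^{6-2K}$.
- The cube $\Lambda$, or some $Q_{6L}(x)$ with $x\in\Lambda$, has a level within $L^{-K-10}$ of $\mu$. By (11), this has probability at most $CL^{-K-1}$.

Their total probability is below $(50L)^{-K}$ when $L$ is large. Outside them, (9) gives $\hat G\le CL^{K+13}$ in all these cubes, so their $\Gamma$ is at most $L^{\theta/2}$.

Let $y$ lie on the boundary of $\Lambda$, and apply the time integral of (3) to $\hat G_\Lambda(x,y)$. If $x$ is good, use $Q_L(x)$. If $x$ is bad, use $Q_{6L}(x)$ first. The outer neighbours of this cube are good, and we then use their cubes of radius $L$. In either case we gain a factor $L^{-\theta/2}$ and move by at most $8L$.

Starting from the origin, we can do this six times. Hence

$$
\Gamma_\Lambda(0)\le L^{-3\theta}L^{\theta/2}\le(50L)^{-\theta}.
$$

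The minimal $L$ needed in this step depends only on $S$ and on an upper bound for $\varrho$.

*Initial scale, any $V_0$.* Let $Q=Q_L(0)$. Inequality (3) for a single site gives

$$
|\epsilon_x|\,\hat G_Q(x,y)\le\delta_{xy}+\sum_{z\sim x}\hat G_Q(z,y). \tag{13}
$$

Let $h_Q$ be the one-particle Hamiltonian. If $h_Q>\mu$, then $(h_Q-\mu)^{-1}$ has nonnegative entries, and (13) implies $\hat G_Q\le(h_Q-\mu)^{-1}$ entrywise.

Tile the lattice by cubes of side $r=\lceil\ln L\rceil$. By (S1), for large $L$ and with probability at least $1-L^{-K}$, every tile meeting $Q$ contains a site $x_0$ with $v_{x_0}\ge1/\varrho$. On such a tile, Cauchy–Schwarz along paths to $x_0$ gives

$$
\sum\psi^2\le2r^3\psi(x_0)^2+6r^4\sum|\nabla\psi|^2 .
$$

Thus $h_Q\ge2\Delta$ with $\Delta=cr^{-4}$. For $\mu\le\Delta$, the Combes–Thomas bound [17] reads $(h_Q-\mu)^{-1}(x,y)\le2\Delta^{-1}e^{-c\Delta|x-y|}$. This proves (12) at a large $L=L_0$, with $\mu_*=\Delta$.

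*Initial scale, large $V_0$.* For any $\mu$, with probability at least $1-24\varrho|Q|$, all sites of $Q$ have $|\epsilon_x|\ge12$. Iterating (13) then gives $\hat G_Q(x,y)\le2^{-|x-y|}$. Choose first $L_0$ large and then $\varrho$ small. ∎

We now work on $\mathbb T_R$ with a distinguished site $x$. For each $y$, let $Q_y$ be the cube centred at $y$ whose radius is the largest $50^jL_0\le|y-x|/4$. Set

$$
\gamma_y(\mu,T)=\min\{1,\Gamma_{Q_y}(y)\}.
$$

We put $\gamma_y=1$ if there is no such radius, or if $T=0$ and $\mu$ is a level of $Q_y$. None of the $\gamma_y$ depends on $v_x$. By Lemma 4 and (S2),

$$
\mathbb E\gamma_y(\mu,T)\le C(1+|y-x|)^{-K}\qquad(\mu\le\mu_*,\ T\ge0). \tag{14}
$$

The case $T=0$ follows by taking the limit, since a given $\mu$ is almost surely not a level. From (3) we obtain

$$
\mathbb E\langle b_x^\dagger b_y\rangle\le C(1+|y-x|)^{-K}, \tag{15}
$$

so there is no condensate.

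Localization also sharpens (11).

**Lemma 5.** *Let $J\subset(-\infty,\mu_*]$ be an interval. For each $x\in\mathbb T_R$, let $A_x$ be an event determined by $(v_y)_{y\ne x}$, with $\mathbb P(A_x)\le\alpha$. Then*

$$
\mathbb E\big[M_{\mathbb T_R}(J)\,\mathbf 1_{\bigcap_xA_x}\big]\le C\sqrt\alpha\,R^3|J|. \tag{16}
$$

*Proof.* Given a level $\mu_k$, take as distinguished site a point $x$ where $|u_k|$ is largest. Apply (4) at $T=0$, just above and just below $\mu_k$. Because coinciding levels have equal profiles, we get $|u_k(y)|\le2\gamma_y(\mu_k,0)$. Therefore

$$
1\le\sum_y|u_k(y)|\le|u_k(x)|^{1/2}Z_x(\mu_k),\qquad Z_x(\mu')=\sum_y\sqrt{2\gamma_y(\mu',0)} .
$$

It follows that

$$
M(J)\,\mathbf 1_{\bigcap A_x}\le\sum_x\sum_ku_k(x)^2\,Z_x(\mu_k)^4\,\mathbf 1_J(\mu_k)\,\mathbf 1_{A_x}.
$$

By (14) and Minkowski's inequality, $\mathbb EZ_x^8\le C$. Lemma 3 and Cauchy–Schwarz now give (16). ∎

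## 6. Absence of simultaneous additions

For a single particle, Minami's estimate [18] shows that nearly degenerate levels are rare. Its proof uses the rank-one structure of the random potential, which is not available for addition energies. We use instead a local modification of the loops, in the spirit of uniqueness proofs in percolation [19].

**Proposition.** *Let $R=\lceil\eta^{-1/100}\rceil$, and let $M$ be the number of levels of $\mathbb T_R$ in $[\mu-\eta,\mu+\eta]$. As $\eta\to0$,*

$$
\mathbb E\big[M\,\mathbf 1_{M\ge2}\big]=o(R^3\eta), \tag{17}
$$

*uniformly for $\mu$ in compact subsets of $(-\infty,\mu_*)$.*

For the proof we consider two replicas at the auxiliary inverse temperature $\beta=1/\eta$. Fix a distinguished site $x$ and the cube $B=Q_\ell(x)$, where $\ell\ge4L_0$ is held fixed as $\eta\to0$.

We may assume that $\max_yv_y\le(\ln\beta)^2$. The opposite event has probability smaller than any power of $\eta$, and $M\le R^3$. We shall bound $\Pr(|N_1-N_2|\ge2)$ from both sides by quantities that do not involve $v_x$.

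### 6.1. Two close levels give number fluctuations

Apply (4) at $T=0$ and at the chemical potentials $\mu\pm\sqrt\eta$. Almost surely, the number of levels between them is at most

$$
X_1=\sum_y\Big[\gamma_y(\mu-\sqrt\eta,0)+\gamma_y(\mu+\sqrt\eta,0)+\mathbf 1\{Q_y\text{ has a level within }\sqrt\eta\text{ of }\mu\}\Big].
$$

By (11) and (14), $\mathbb EX_1\le C+CR^9\sqrt\eta\le C$. For small $\eta$, Lemma 2 gives $\Phi\le X_1+1$.

Suppose $M\ge2$, and let $\mu_k,\mu_{k+1}$ lie within $\eta$ of $\mu$. The ground states with $k-1$ and $k+1$ particles are at most $M\eta$ above the minimum of $H-\mu N$. Each has thermal probability at least $e^{-M-\Phi}$. Hence

$$
\Pr(|N_1-N_2|\ge2)\ge e^{-4X_1-2}. \tag{18}
$$

### 6.2. Confinement of the crossing curves

Divide the time circle into $q=\lceil\sqrt\beta\,\rceil$ windows of length $\tau=\beta/q$. Let $s$ be the midpoint of a window, and put $\delta=(\ln\beta)^{-3}$. We call the window *regular* if three conditions hold:

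- (a) No jump touches $B$ during $[s,s+\delta]$.
- (b) Some site of $B$ has $m\ne1$ at time $s$.
- (c) The crossing curves of the window meet the time slice $s$ only inside $B$.

The mean rate of jumps along a bond is $\langle b_y^\dagger b_z+b_z^\dagger b_y\rangle\le1$ in each replica. Condition (a) therefore fails with probability at most $C|B|\delta$.

If $\epsilon_y>0$, then (4) with $Q=\{y\}$ gives $\langle n_y\rangle\le7/\epsilon_y$. Condition (b) therefore fails with probability at most

$$
X_2=\frac{14}{\max_{y\in B\setminus\{x\}}(\epsilon_y)_+}.
$$

By (S1), $X_2\to0$ in probability as $\ell\to\infty$, uniformly in $R$.

For (c), note that a crossing curve meets every time slice $s'$ of the window. By (5), the failure probability is at most

$$
2\sum_{y\notin B}\sum_{y'}\frac1\tau\int_{\rm window}G(y,s;y',s')\,G(y',s';y,s)\,ds'.
$$

In each term, let $z$ be whichever of $y,y'$ is farther from $x$. Keep the factor that has its removal at $z$, and bound the other by one. Apply (3) with the cube $Q_z$, and then (9). The failure probability is then at most

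$$
X_3=C\sum_{z\notin B}|z-x|^3\Big[\gamma_z(\mu,\eta)+\min\Big\{1,\frac{3|Q_z|}{\tau\Delta_z}\Big\}\Big],
$$

where $\Delta_z$ is the distance from $\mu$ to the levels of $Q_z$. Using (14), and (11) for the event $\Delta_z<\tau^{-1/2}$, we find

$$
\mathbb EX_3\le C\ell^{6-K}+CR^{12}\tau^{-1/2}.
$$

The last term is $O(\eta^{13/100})$.

### 6.3. Reconnection

Let $\mathcal A$ be the event that every window has at least two crossing curves. It contains the event $|N_1-N_2|\ge2$.

Take a configuration $m\in\mathcal A$ whose $i$-th window is regular. Follow each crossing curve from the bottom to the top, and choose a point where it passes time $s$ upwards. By (c), these points lie in $B$. Group them in pairs, leaving out at most one. We reconnect each pair in turn by inserting jumps in $B\times[s,s+\delta]$, in three steps.

1. **Bring the two curves to neighbouring sites.** Call a site with $m\ne1$ a vacancy; there is one by (b). A jump between a vacancy and a neighbouring site with $m=1$ exchanges their values and carries the curve across the bond. The cube $B$ stays connected when any two sites are deleted. We can therefore bring a vacancy to any other site without disturbing the two chosen curves; if it meets a second vacancy, we continue with that one. In this way we move the first curve, step by step, next to the second.
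2. **Reconnect them.** On the bond between them, insert the jumps $(1,1)\to(2,0)\to(1,1)$. This joins the two lower segments to each other, and likewise the two upper segments.
3. **Undo step 1**, by inserting its jumps reversed and in the opposite order.

All other connections are unchanged. The two chosen curves are replaced by one that returns to the bottom and one that returns to the top. After all pairs have been treated, window $i$ has at most one crossing curve, and the other windows are as before.

We now compare weights using (6). The number $j$ of inserted jumps is bounded in terms of $\ell$, and their ordered times fill a volume $\delta^j/j!$. The number of loops changes by at most $|B|$. The potential factor changes by at most $\exp(2\delta\sum_{y\in B}|\epsilon_y|)$, which tends to one. By (a), the original configuration is recovered by deleting the jumps in $B\times[s,s+\delta]$. The set of modified configurations therefore has probability at least

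$$
(\ln\beta)^{-C(\ell)}\,\Pr(\mathcal A,\ \text{window }i\text{ regular}).
$$

These sets are disjoint for different $i$, since $i$ is the only window with fewer than two crossing curves. Summing over $i$ and using time-translation invariance, we get

$$
\Pr(\mathcal A,\ \text{a given window is regular})\le\frac{(\ln\beta)^{C(\ell)}}{q}.
$$

Together with section 6.2, this yields

$$
\Pr(|N_1-N_2|\ge2)\le X_2+X_3+\omega_\ell(\eta), \tag{19}
$$

where $\omega_\ell(\eta)$ is deterministic and tends to zero with $\eta$.

### 6.4. Proof of the Proposition

By (18) and (19), if $M\ge2$ then the event

$$
A_x=\{e^{-4X_1-2}\le X_2+X_3+\omega_\ell(\eta)\}
$$

occurs for every choice of $x$. This event does not involve $v_x$. Moreover, $\mathbb EX_1$ is bounded, while $X_2+X_3+\omega_\ell$ tends to zero in probability when first $\eta\to0$ and then $\ell\to\infty$. Thus $\mathbb P(A_x)\to0$ in the same limit. Lemma 5 gives (17). ∎

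## 7. Low temperature thermodynamics

### 7.1. Equation of state at $T=0$

Let $n_R=\partial_\mu p_R=\mathbb E\langle n_0\rangle_{\mathbb T_R}$. Compare two tori, of sides $R$ and $R'\ge R$, with a cube whose radius $50^jL_0$ lies between $R/400$ and $R/8$. By (4), (12) and (S2),

$$
|n_R-n_{R'}|\le CR^{-K}\qquad(\mu\le\mu_*,\ T\ge0).
$$

All levels are nonnegative, so Lemma 2 gives $0\le p_R(-1,T)\le Te^{-1/T}$. We integrate from $\mu=-1$ and let $R'\to\infty$. On bounded intervals within $[-1,\mu_*]$ this gives

$$
|n_R(\mu,0)-\bar n(\mu)|\le CR^{-K},\qquad|p_R(\mu,T)-p(\mu,T)|\le CR^{-K}+2Te^{-1/T}. \tag{20}
$$

Lemma 5 with $\alpha=1$ shows that $\bar n$ is Lipschitz on $(-\infty,\mu_*]$.

We have $\bar n(0)=0$ and $\bar n(\mu)>0$ for every $\mu>0$. Indeed, in a tiling by large cubes, a positive fraction of the cubes have $v<\mu/4$ throughout and a one-particle state below $\mu/2$. Placing one particle in each of them shows that $p(\mu,0)>0$.

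Set $n_*=\bar n(\mu_*)$. For large $V_0$ we may let $\mu_*\to\infty$, which gives $n_*=1$.

The Lipschitz function $\bar n$ maps to a null set both the points where it is not differentiable and those where its derivative vanishes. Almost every $n\in(0,n_*)$ is therefore of the form $\bar n(\mu_0)$, with $\mu_0<\mu_*$ and $0<\kappa=\bar n'(\mu_0)<\infty$. We fix such a point.

### 7.2. Thermal pressure

Let $\phi(w)=\ln(1+e^{-|w|})$, whose integral over the real line is $\pi^2/6$. In the thermodynamic limit, Lemma 2 becomes

$$
p(\mu,T)-p(\mu,0)\le T\int\phi\Big(\frac{\mu'-\mu}T\Big)\,d\bar n(\mu'). \tag{21}
$$

For the converse, fix $A>0$, put $\eta=AT$, and take $R$ and $M$ as in the Proposition. If $M=1$, let $\mu_k$ be the level in the interval. Keeping only the ground states with $k-1$ and $k$ particles gives $\Phi\ge\phi((\mu_k-\mu)/T)$. Since $\Phi\ge0$ and $\phi\le1$, in all cases

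$$
\Phi\ge\sum_{|\mu_k-\mu|\le AT}\phi\Big(\frac{\mu_k-\mu}T\Big)-M\,\mathbf 1_{M\ge2}.
$$

We average over the disorder and use (17) and (20), noting that $R^{-K}=O(T^3)$. The result is

$$
p(\mu,T)-p(\mu,0)\ge T\int_{|\mu'-\mu|\le AT}\phi\Big(\frac{\mu'-\mu}T\Big)\,d\bar n(\mu')-o(T^2), \tag{22}
$$

uniformly for $\mu$ near $\mu_0$.

As $T\to0$, the function $[\bar n(\mu_0+Tw)-\bar n(\mu_0)]/T$ converges locally uniformly to $\kappa w$, and it is bounded by $C|w|$. Integrate by parts in (21) and (22), let $T\to0$, and then let $A\to\infty$. The two bounds coincide:

$$
p(\mu,T)-p(\mu,0)=\frac{\pi^2}6\kappa T^2+o(T^2)\qquad\text{uniformly for }|\mu-\mu_0|\le2T. \tag{23}
$$

### 7.3. Fixed density

The free energy is $f(n,T)=\sup_\mu[\mu n-p(\mu,T)]$. Hence

$$
g(T):=f(n,0)-f(n,T)=\inf_\mu\big[p(\mu,T)-p(\mu,0)+D(\mu)\big],
$$

where $D(\mu)=p(\mu,0)-p(\mu_0,0)-n(\mu-\mu_0)$.

The function $D$ is convex and nonnegative. It vanishes at $\mu_0$, and $D(\mu_0\pm2T)=2\kappa T^2+o(T^2)$. Because $2>\pi^2/6$, values with $|\mu-\mu_0|>2T$ do not contribute to the infimum at small $T$. By (23),

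$$
g(T)=\frac{\pi^2}6\kappa T^2+o(T^2).
$$

Since $g$ is convex, this asymptotic relation can be differentiated, using either one-sided derivative. The identities $s=g'$ and $e(n,T)-e(n,0)=Tg'-g$ then give (2). The theorem is proved. ∎

## 8. Conclusions

The quadratic law predicted in [1] and fitted in [8] is exact as $T\to0$ in the three-dimensional Bose glass of model (1), and its coefficient is fixed by the ground-state equation of state. The entropy satisfies $s/(\kappa T)\to\pi^2/3$, whatever the intensity and correlation length of the speckles. To leading order, the thermal excitations are single additions or removals of a particle, with the entropy of Fermi levels. Since a path-integral simulation can measure both $e$ and $\kappa$, equation (2) gives a test of the Bose glass with no adjustable parameter.

The proof has limits. It treats the lattice hard core rather than continuum hard spheres, and a smooth spectral filter rather than the sharp cutoff used in [8]. It may omit a null set of densities and gives no rate for the remainder. At moderate disorder, the density $n_*$ is small and is not identified with the superfluid threshold. In particular, the $T^2$ fit of [8] concerns a gas that turns superfluid on further cooling, so its coefficient need not satisfy (2).
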